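\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\oo}{\mathfrak o}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\SO}{\mathit{SO}}
\newcommand{\fL}{f_{\mathrm{Lef}}}
\newcommand{\fE}{f_{\mathrm{EP}}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ep}{ep}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Gal}{Gal}
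\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Nrd}{Nrd}

\begin{document}

\title{Galois periods and the Tate conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E/F$ be a quadratic extension of totally real number fields. Let $H$ be the unitary group over $F$ of a division algebra of degree $n$, of signature $(n-1,1)$ at one real place and definite at the others. The group $\Res_{E/F}H$ gives rise to Kottwitz's projective Shimura varieties of dimension $2n-2$, and $H$ gives cycles of middle dimension on them. Under local conditions on the fields, the algebra and the level, we prove the Tate conjecture for these varieties, for every $n$, in every codimension and over every number field of definition. The Tate classes are spanned by Chern classes and by the cycles coming from $H$. This carries the theorem of Harder, Langlands and Rapoport on Hilbert modular surfaces over to arbitrary rank. The main step is to show that a pole of the Asai $L$-function forces the non-vanishing of the period over $H$.
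\end{abstract}

\maketitle

\section{Introduction}

Let $E/F$ be a quadratic extension of number fields, and let $\A$ be the ring of adeles of $F$. Let $H$ be a reductive group over $F$ and put $G=\Res_{E/F}H$. A cuspidal automorphic representation of $G(\A)$ is called \textit{distinguished} by $H$ if the \textit{Galois period}
\[P_H(\varphi)=\int_{H(F)\backslash H(\A)}\varphi(h)\,dh,\]
taken modulo the center if necessary, is not identically zero on it.

This notion was introduced by Harder, Langlands and Rapoport \cite{hlr86} for a geometric purpose. The \textit{Tate conjecture} for a smooth projective variety $X$ over a number field $k$ asserts that the cycle class map
\begin{equation}\label{tate}
CH^i(X_k)\otimes\Q_\ell\longrightarrow H^{2i}(X_{\overline\Q},\Q_\ell(i))^{\Gal(\overline\Q/k)}
\end{equation}
is surjective. On a Hilbert modular surface, a Tate class over an abelian field in the cuspidal cohomology gives a pole of a twisted Asai $L$-function. The pole gives a non-zero Galois period for $H=GL_2$, and the period shows that the class comes from modular curves. The remaining classes were treated in \cite{kli87,mr87}, and compact quaternionic surfaces were studied in \cite{lai85}.

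For $H=GL_n$, the analytic part of this argument is well understood. Flicker related the period to the pole of the Asai $L$-function \cite{fli88}, and Anandavardhanan and Matringe proved that the essential vector is a test vector for the local periods \cite{am17}. However, $GL_n$ has no Shimura variety when $n>2$. Unitary groups do have Shimura varieties, but Flicker's integral does not apply to them. Getz and Wambach \cite{gw14} introduced a relative trace formula to get around this. For quasi-split unitary groups, and under local hypotheses on $\pi$, they showed that a pole implies that some representation nearly equivalent to $\pi$ is distinguished, and they obtained cohomologically non-trivial cycles of middle dimension. The Tate conjecture itself is known for Picard modular surfaces \cite{br92}, in part for Hilbert modular fourfolds \cite{ram04}, and away from the middle third of the degrees for compact ball quotients attached to Hermitian forms \cite{bmm16}.

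The aim of this paper is to prove the conjecture, middle degree included, for a family of unitary Shimura varieties of every even dimension. We now describe them.

Let $E/F$ be a quadratic extension of totally real fields, let $K/F$ be a totally imaginary quadratic extension, and put $M=KE$. Write $\Gal(M/F)=\{1,\sigma,c,\sigma c\}$, with
\[K=M^\sigma,\qquad E=M^c,\qquad K'=M^{\sigma c}.\]
Let $B$ be a central division algebra of degree $n\geq2$ over $K$, with an involution $*$ inducing $c$ on $K$. From now on $H$ is the $F$-group $\{g\in B^\times\mid g^*g=1\}$. Thus $G$ is the unitary group of $D=B\otimes_FE$. We assume throughout:
\begin{enumerate}
\item[(H1)] Every place of $F$ splits in at least one of $E$, $K$, $K'$.
\item[(H2)] There is a non-empty finite set $\Sigma$ of finite places of $F$, completely split in $M$, such that $B$ is a division algebra at the places above $\Sigma$ and is split elsewhere.
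\item[(H3)] $H$ is quasi-split at every finite place outside $\Sigma$.
\end{enumerate}
Condition (H1) concerns only the places that ramify in $M$, and (H3) is automatic if $n$ is odd.

Let $\cU$ be the set of finite places of $F$ that split in $E$ but not in $K$. For $v\in\cU$ we have $G(F_v)=H(F_v)\times H(F_v)$. By (H1), at every other finite place $G(F_v)$ is a product of groups $D_w^\times$, with $w$ a place of $M$. Let $\cG$ be the restricted product of the $G(F_v)$ over these other finite places. We call a compact open subgroup $L$ of $G(\A_f)$ \textit{good} if
\[L=L^0\times L',\qquad L^0=\prod_{v\in\cU}(L_v\times L_v),\]
where $L_v\subset H(F_v)$ is hyperspecial if $v$ is unramified in $K$, and is a special maximal compact subgroup otherwise. The subgroup $L'\subset\cG$ is arbitrary.

Let $\cD$ be the Hermitian symmetric domain of $H(F\otimes\R)$ and let $d$ be its complex dimension. Let $\widetilde G$ be the $\Q$-group of those $g\in D^\times$ for which $g^*g\in\mathbb G_m$. For a neat compact open subgroup $\widetilde L$ of $\widetilde G(\A_{\Q,f})$, the Shimura variety studied by Kottwitz in \cite{kot92} is the smooth projective variety $X$ over the reflex field with
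\[X(\C)=\widetilde G(\Q)_+\backslash\,\cD\times\cD\times\widetilde G(\A_{\Q,f})/\widetilde L.\]
Here the subscript $+$ means that $g^*g>0$. A \textit{Galois cycle} on $X$ is the image of $\Delta\times\{g\}$ for some $g$, where $\Delta$ is the diagonal of $\cD\times\cD$. It is a closed subvariety of dimension $d$.

\begin{theorem}\label{1}
Suppose that $H$ has signature $(n-1,1)$ at one real place and is definite at the others, so that $\dim X=2n-2$. Suppose that $\widetilde L\cap G(\A_f)$ is good and contains the reduced norm one subgroup of $D_{w_0}^\times$ for one place $w_0$ above $\Sigma$. Then the map \eqref{tate} is surjective for every $i$, every prime $\ell$ and every finite extension $k$ of the reflex field.

More precisely, every Tate class is a linear combination of classes of Galois cycles and of monomials, on the connected components of $X_{\overline\Q}$, in the first Chern classes of the two summands of the tangent bundle.
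\end{theorem}

\begin{remark}\label{examples}
Condition (H1) holds for $F=\Q$, $E=\Q(\sqrt2)$, $K=\Q(\sqrt{-7})$. It also holds for $F=\Q(\sqrt3)$, $E=F(\sqrt{13})$, $K=F(\sqrt{-1})$. Given the fields and the signatures, $(B,*)$ exists for every non-empty $\Sigma$ if $n$ is odd, and for every non-empty $\Sigma$ whose cardinality has the right parity if $n$ is even \cite[\S2]{clo91}.
\end{remark}

\begin{remark}
Chern classes alone do not suffice. The normal bundle of $\Delta$ is its tangent bundle, so an embedded Galois cycle $Z$ has self-intersection $\chi(Z)\neq0$. One can shrink $L'$ so that $Z$ stays fixed while the volume of the component $X^\circ$ containing it tends to infinity. If $[Z]$ were a combination of the Chern monomials, its self-intersection would be $O(\mathrm{vol}(Z)^2/\mathrm{vol}(X^\circ))$.
\end{remark}

Theorem \ref{1} rests on a result about periods which holds for all signatures. Put
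\[\Sh_L=G(F)\backslash\,\cD\times\cD\times G(\A_f)/L,\qquad \cH^i=\varinjlim_{L'}H^i(\Sh_{L^0L'},\C),\]
with $L^0$ fixed. Galois cycles on $\Sh_L$ are defined as on $X$, and we let $\cZ\subset\cH^{2d}$ be the span of their classes. These spaces are semisimple representations of $\cG$. Each irreducible constituent of $\cH^*$ has a base change to $GL_n(\A_M)$ (cf. Proposition \ref{cohomology}).

\begin{theorem}\label{2}
Let $\varrho$ be an irreducible constituent of $\cH^*$ whose base change $\Pi$ is cuspidal. Suppose that the Asai $L$-function of $\Pi$ relative to $M/K$ has a pole at $s=1$. Then $\varrho$ is the $\cG$-component of an automorphic representation of $G(\A)$ that is distinguished by $H$, and $\varrho$ occurs in $\cZ$.
\end{theorem}

At a place outside $\Sigma$ that splits in $K$, the local pair is $(GL_n(E_v),GL_n(F_v))$. The theorem of \cite{am17} then shows that the cycle is detected by essential vectors (cf. Corollary \ref{essential}).

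\begin{remark}\label{scope}
We prove the surjectivity of \eqref{tate}; we do not address Tate's further conjecture on poles of $L$-functions. At a deeper level at $\cU$, different members of an $L$-packet appear in the cohomology, and one expects Tate classes that Galois cycles do not reach. Mok's endoscopic classification \cite{mok15}, which depends on the stabilization of the twisted trace formula and so on the twisted weighted fundamental lemma, is used only in Lemma \ref{spherical}, at the places of $\cU$ that ramify in $K$. There are no such places in the second example of Remark \ref{examples}.
\end{remark}

To prove Theorem \ref{2}, we compare $P_H$ with the product of Flicker's period and a unitary period on $GL_n(\A_M)$. The idea of this comparison is due to Getz and Wambach \cite{gw14}, who also proved a fundamental lemma for it. For the Tate conjecture one has to reach every representation in the cohomology, including those with no supercuspidal component, and one has to control the inner form and the local components. We do this with an explicit bijection between the two spaces of orbits, which gives all the matching that we need at the finite places (Section \ref{sec-orbits}), and with the multipliers of Beuzart-Plessis, Liu, Zhang and Zhu \cite{blzz21}. The comparison is made in Sections \ref{sec-rtf} and \ref{sec-period}. Section \ref{sec-coh} computes the multiplicities in $\cH^*$, and both theorems are proved in Section \ref{sec-tate}.

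\section{Preliminaries}\label{prelim}

Let $\cP$ be the set of finite places of $F$ that split completely in $M$. We write $F_\infty=F\otimes\R$. Cuspidal representations are taken to be unitary. A representation $\Pi$ of $GL_n(\A_M)$ is \textit{conjugate self-dual} if $\Pi^c\simeq\Pi^\vee$. We denote by $\tau_0$ the unique irreducible generic unitary representation of $GL_n(\C)$ that has non-zero relative Lie algebra cohomology with trivial coefficients. It is tempered.

Let $\chi$ be a unitary Hecke character of $K$. A cuspidal representation $\Pi$ of $GL_n(\A_M)$ is \textit{$\chi$-distinguished} if its central character restricts to $\chi^n$ on $\A_K^\times$ and
\[\int_{\A_K^\times GL_n(K)\backslash GL_n(\A_K)}\varphi(h)\chi(\det h)^{-1}dh\neq0\]
for some $\varphi\in\Pi$. If $\chi=1$, we say that $\Pi$ is \textit{distinguished}. The first two parts of the next theorem come from \cite{fli88,fli91}, and the third is proved in \cite{jac10}.

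\begin{theorem}\label{known}
Let $\Pi$ be a cuspidal representation of $GL_n(\A_M)$.
\begin{enumerate}
\item $\Pi$ is distinguished if and only if its (partial) Asai $L$-function relative to $M/K$ has a pole at $s=1$.
\item If $\Pi$ is $\chi$-distinguished, then $\Pi^\sigma\simeq\Pi^\vee\otimes(\chi\circ N_{M/K})$. Conversely, if this isomorphism holds, then $\Pi$ is $\chi'$-distinguished for exactly one of the two characters $\chi'$ with $\chi'\circ N_{M/K}=\chi\circ N_{M/K}$.
\item If $\Pi^{\sigma c}\simeq\Pi$, then $\Pi$ has a non-zero period over the quasi-split unitary group of $M/K'$.
\end{enumerate}
\end{theorem}

We fix an isomorphism $\overline\Q_\ell\simeq\C$. The following is proved in \cite{ht01,ty07}, and in \cite{car14} at the places above $\ell$.

\begin{theorem}\label{galois}
Let $\Pi$ be cuspidal and conjugate self-dual, equal to $\tau_0$ at every infinite place and square integrable at some finite place. Then $\Pi$ is tempered. There is a semisimple representation $\rho:\Gal(\overline\Q/M)\to GL_n(\overline\Q_\ell)$ whose geometric Frobenius eigenvalues at almost every $w$ are $q_w^{(n-1)/2}$ times the Satake parameters of $\Pi_w$. If $\Pi_w$ is a twist of the Steinberg representation, then the monodromy operator of $\rho$ at $w$ has rank $n-1$.
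\end{theorem}

In the last case, the restriction of $\rho$ to any open subgroup is both semisimple and indecomposable, hence irreducible.

\begin{lemma}\label{rigid}
Let $\Pi$ be a tempered cuspidal representation of $GL_n(\A_M)$. An isobaric representation that agrees with $\Pi$ at almost all places above $\cP$ is equal to $\Pi$.
\end{lemma}

\begin{proof}
Write it as $\boxplus_i\Pi_i|\det|^{s_i}$, with $\Pi_i$ cuspidal and $s_i$ real. The absolute values of the Satake parameters at one place show that every $s_i$ is zero. The quotient of partial $L$-functions
\[L(s,\Pi\times\Pi^\vee)^{-1}\prod_iL(s,\Pi_i\times\Pi^\vee)\]
is an Euler product over places of degree at least two. As $\Pi$ is tempered, the bound of \cite{lrs99} for the $\Pi_i$ shows that it converges absolutely near $s=1$. Thus some $L(s,\Pi_i\times\Pi^\vee)$ has a pole at $s=1$, and $\Pi_i=\Pi$.
\end{proof}

\section{Orbits and orbital integrals}\label{sec-orbits}

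\subsection{Two symmetric spaces}

Let $B'=M_n(K)$, with the involution $g^*=J^{-1}\,{}^tg^cJ$, where $J$ is the anti-diagonal matrix with entries $1$. On $B\otimes_FE$ and $B'\otimes_FE$ we extend $*$ linearly over $E$ and let $\sigma$ act through $E$. Put
\[H'=\Res_{K/F}GL_n,\qquad G'=\Res_{M/F}GL_n.\]
We consider the following $F$-varieties, with right actions of $G$ and $G'$ respectively:
\begin{align*}
S&=\{s\in G\mid s^\sigma s=1\}, & s\cdot g&=(g^\sigma)^{-1}sg,\\
Y&=\{y\in G'\mid y^{\sigma*}=y\}, & y\cdot g&=g^{\sigma*}yg.
\end{align*}
The stabilizer $U\subset G'$ of $1\in Y$ is the quasi-split unitary group of $M/K'$. We put $\nu(y)=(y^\sigma)^{-1}y$. To compare the $H$-orbits in $S$ with the $H'$-orbits in $Y$, we introduce for $C\in\{B,B'\}$ the variety
\[\widehat S_C=\{(h,s)\in C^\times\times(C\otimes_FE)^\times\mid h^*=h,\ s^\sigma s=1,\ s^*hs=h\},\]
on which $C^\times$ acts by $(h,s)\cdot g=(g^*hg,g^{-1}sg)$. The fiber $h=1$ of $\widehat S_B$ is $S$.

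Let $k$ be $F$ or one of its completions. The \textit{invariant} of a $k$-point $s$, $(h,s)$ or $y$ is the reduced characteristic polynomial $P\in(M\otimes_Fk)[t]$ of $s$ or of $\nu(y)$. A subscript $P$ denotes the set of points with invariant $P$. Both $P^\sigma$ and $P^c$ are the monic polynomial whose roots are the inverses of those of $P$. Hence $\sigma$ and $c$ extend to involutions of
\[A_P=(M\otimes_Fk)[t]/(P)\]
sending $t$ to $t^{-1}$. If $k_P$ is the subalgebra fixed by both, then $A_P=k_P\otimes_FM$ by Galois descent. We call $P$ \textit{regular} if its discriminant is invertible. In that case $k_P$ is \'etale of degree $n$ over $k$. We then let $T_P$ be the norm one torus of $k_P\otimes K$ over $k_P$, and we put
\[\Gamma_P=k_P^\times/N(k_P\otimes K)^\times.\]

\begin{lemma}\label{orbits}
\begin{enumerate}
\item There is $b\in A_P^\times$ with $b^{\sigma c}=b$ and $b=tb^\sigma$. For any such $b$, the map $(h,s)\mapsto hb(s)$ is an $H'(k)$-equivariant bijection $\widehat S_{B'}(k)_P\to Y(k)_P$.
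\item Let $P$ be regular. Then $\widehat S_C(k)_P$ is non-empty if and only if $k_P\otimes K$ embeds in $C\otimes_Fk$ as a maximal \'etale subalgebra. In that case the stabilizers are $T_P$, and $\Gamma_P$ acts simply transitively on the set of orbits by $(h,s)\mapsto(ha(s),s)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The existence of $b$ is Hilbert's Theorem 90 for $k_P\otimes K'$ over $k_P$. Given $(h,s)$ and $a\in A_P$, we have $a(s)^\sigma=a^\sigma(s)$ and $a(s)^*h=ha^c(s)$. So $y=hb(s)$ satisfies
\[y^{\sigma*}=hb^{\sigma c}(s)=y,\qquad \nu(y)=b^\sigma(s)^{-1}b(s)=s.\]
Conversely, given $y$, the element $s=\nu(y)$ satisfies $s^\sigma s=1$ and $s^{\sigma*}y=ys$. It follows that $h=yb(s)^{-1}$ satisfies $h^{\sigma*}=h$, $h^\sigma=ys^{-1}b^\sigma(s)^{-1}=h$ and $s^{\sigma*}h=hs$. Applying $\sigma$ to the last relation gives $s^*hs=h$. This proves (1).

For (2), to give $s$ with $s^\sigma s=1$ and invariant $P$ is to give an embedding $\iota$ of $A_P^\sigma=k_P\otimes K$ as a maximal \'etale subalgebra, and any two such embeddings are conjugate. The condition $s^*hs=h$ says that $\iota(x)^*h=h\iota(x^c)$ for all $x$. By the conjugacy of embeddings, the invertible solutions $h$ form a non-empty torsor under $(k_P\otimes K)^\times$, which is stable under $*$. By Hilbert's Theorem 90, those with $h^*=h$ form a non-empty torsor under $k_P^\times$. Finally, an element $\iota(x)$ of the centralizer of $s$ sends $h$ to $h\iota(xx^c)$.
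\end{proof}

Thus $\Gamma_P$ also acts simply transitively on $Y(k)_P/H'(k)$. We write this action as $y\mapsto ya$, where $ya$ stands for $y\,a(\nu(y))$.

\subsection{Matching at the finite places}

By (H2) and (H3), we may identify $(B_v,*)$ with $(B'_v,*)$ at every finite place $v\notin\Sigma$. We do so compatibly with integral structures at almost all places, and in such a way that $L_v=H(\oo_v)$ for all $v\in\cU$ unramified in $K$. The Haar measures give volume one to the groups $L_v$, and to the groups of integral points at the places outside $\Sigma$ that are unramified in $M$ or split in $K$.

For $P$ regular over $F_v$, and test functions $f$ on $S(F_v)$ and $f'$ on $Y(F_v)$, put
\[O(s,f)=\int_{T_P(F_v)\backslash H(F_v)}f(s\cdot h)\,dh,\qquad O(y,f')=\int_{T_P(F_v)\backslash H'(F_v)}f'(y\cdot h)\,dh,\]
with the same measure on $T_P(F_v)$. Let $\SO_P(f)$ and $\SO_P(f')$ be the sums of these integrals over all orbits with invariant $P$. We say that $f$ and $f'$ \textit{match} if $\SO_P(f)=\SO_P(f')$ for all regular $P$. For $v\in\Sigma$, a point is \textit{elliptic} if $P$ is regular and $k_P$ is a field.

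\begin{lemma}\label{matching}
Let $v$ be a finite place.
\begin{enumerate}
\item If $v\notin\Sigma$ is unramified in $M$, then $1_{S(\oo_v)}$ and $1_{Y(\oo_v)}$ match.
\item If $v\in\cU$, then every $f$ matches some $f'$.
\item If $v\notin\Sigma$ splits in $K'$, then every $f'$ supported on $1\cdot G'(F_v)$ matches some $f$.
\item If $v\notin\Sigma$ splits in $K$, identify $G(F_v)$ with the first factor of $G'(F_v)=GL_n(E_v)^2$. There is a $G(F_v)$-equivariant map $f'\mapsto f$ such that $f$ matches $f'$. It sends $1_{Y(\oo_v)}$ to $1_{S(\oo_v)}$ if $v\in\cP$.
\item If $v\in\Sigma$, then every $f'$ with elliptic support matches some $f$ with elliptic support.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The argument is modelled on \cite{kot86}. Both sides vanish unless $P$ is integral. If it is, the subring of $(\oo_M\otimes\oo_v)[t]/(P)$ fixed by $\sigma$ and $c$ is semi-local, and its tensor product with $\oo_{K'}$ is an \'etale quadratic extension of it. By Hilbert's Theorem 90, we may take $b$ in Lemma \ref{orbits} to be a unit of this extension. We obtain an $H'(\oo_v)$-equivariant bijection $\widehat S_{B'}(\oo_v)_P\to Y(\oo_v)_P$. Every $h=h^*$ in $H'(\oo_v)$ is of the form $g^*g$ with $g\in H'(\oo_v)$. So we get a bijection
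\[S(\oo_v)_P/H(\oo_v)\longrightarrow Y(\oo_v)_P/H'(\oo_v)\]
that preserves stabilizers. On either side, $\SO_P$ is the sum over these orbits of the inverse volumes of the stabilizers.

For (2) and (3), let $\widehat S^1\subset\widehat S_{B'}(F_v)$ be the open and closed subset where $h$ is of the form $g^*g$. The map $(s,g)\mapsto(1,s)\cdot g$ makes $S(F_v)\times H'(F_v)$ a principal $H(F_v)$-bundle over $\widehat S^1$. A test function on this product can be pushed forward to $S(F_v)$ and to $\widehat S^1$, and the two results have the same orbital integrals. Both push-forward maps are surjective. We may therefore replace $S(F_v)$ by $\widehat S^1$.

For $\lambda\in K'_v$, the element $b=\lambda+\lambda^\sigma t$ satisfies $b^{\sigma c}=b=tb^\sigma$. It gives an equivariant homeomorphism between the parts of $\widehat S_{B'}(F_v)$ and $Y(F_v)$ that lie over the open set of those $P$, regular or not, for which $b\in A_P^\times$. If $v\in\cU$, this set is defined by $P(-\lambda/\lambda^\sigma)\neq0$. These sets cover all invariants as $\lambda\neq0$ varies, and (2) follows by a partition of unity.

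In case (3), let $\lambda$ be a non-trivial idempotent of $K'_v$. Then $b$ is invertible for every $P$, and $\lambda h=\lambda y$. Multiplication by $\lambda$ identifies $(B'_v,*)$ with $(\lambda(B'_v\otimes E),\sigma*)$. So if $y=g^{\sigma*}g$, then $(h,s)\in\widehat S^1$. This proves (3).

In case (4), the first projection identifies $Y(F_v)$ with $GL_n(E_v)$, on which $H'(F_v)=GL_n(F_v)^2$ acts by right and left translations. The map $\nu$ identifies $GL_n(F_v)\backslash GL_n(E_v)$ with $S(F_v)$, and
\begin{equation}\label{push}
f(\nu(y))=\int_{GL_n(F_v)}f'(xy)\,dx
\end{equation}
has the required properties. In case (5), the same formula gives a function supported on the regular elliptic set of $GL_n(F_v)$. We transfer it to $S(F_v)\simeq H(F_v)$, which is the multiplicative group of a division algebra.
\end{proof}

\subsection{Places that split in $E$}\label{split}

Let $v$ split in $E$. Then $S(F_v)=H(F_v)$ and $Y(F_v)=GL_n(K_v)$, with
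\[s\cdot(g_1,g_2)=g_2^{-1}sg_1,\qquad y\cdot(g_1,g_2)=g_2^*yg_1.\]
Put $\theta(g)=(g^*)^{-1}$. Then $\nu(y)=\theta(y)y$, and our notion of matching is that of stable base change. For $v\in\cU$ we fix a function $e_v$ on $GL_n(K_v)$ matching $1_{L_v}$, and we take $e_v=1_{Y(\oo_v)}$ if $v$ is unramified in $K$.

If $\tau\simeq\tau\circ\theta$ is an irreducible unitary representation of $GL_n(K_v)$, we choose an intertwining operator $A_\tau$ with $A_\tau^2=1$, and we put $\tr_\theta\tau(f')=\tr(A_\tau\tau(f'))$. For a test function $\phi$ on $G'$, at any place or over $\A$, let $\phi^Y$ be the function on $Y$ supported on the orbit of $1$ with
\[\phi^Y(1\cdot g)=\int_U\phi(ug)\,du.\]
Since $A_\tau\tau(g_2^*)=\tau(g_2)^{-1}A_\tau$, we have
\begin{equation}\label{twisted}
\tr_\theta\tau(\phi^Y)=\tr\Big(A_\tau\int\phi(g_1,g_2)\,\tau(g_1)\tau(g_2)^{-1}dg_1dg_2\Big).
\end{equation}
The right hand side depends only on the operator $(\tau\otimes\tau^\vee)(\phi)$.

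Every real place $v$ splits in $E$. There we call a regular point \textit{elliptic} if $T_P(F_v)$ is compact, and we give this group volume one. Let $H(F_v)=U(p_v,n-p_v)$. We use two compactly supported functions, for which we refer to \cite{lab91} and \cite[\S A.1]{cl99}.
\begin{itemize}
\item The \textit{Euler-Poincar\'e function} $\fE$ on $H(F_v)$. Its trace on an irreducible representation $\delta$ is the Euler characteristic $\ep(\delta)$ of the relative Lie algebra cohomology of $\delta$.
\item The \textit{Lefschetz function} $\fL$ on $GL_n(\C)$. Its twisted trace on $\tau$ is the Lefschetz number of $\theta$ on the cohomology of $\tau$. This is $2^n$ for the trivial representation, $\pm2^n$ for $\tau_0$, and zero for any other generic unitary $\tau$.
\end{itemize}
The regular orbital integrals of both functions are $1$ at elliptic points and $0$ elsewhere. An elliptic invariant has $\binom n{p_v}$ orbits in $S(F_v)$ and $2^n$ orbits in $Y(F_v)$. So $\fL$ matches a positive multiple of $\fE$. We use the same symbols for the products of these functions over several real places.

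We will need Schwartz functions on $Y(F_\infty)$, by which we mean functions whose derivatives decay faster than any power of an algebraic norm. For $P$ regular over $F_\infty$, let $\eta_\infty$ be the character of $\Gamma_P$ given by the sign of the norm from $k_P$ to $\R$. We say that $f'$ is \textit{balanced} if
\[\sum_{a\in\Gamma_P}\eta_\infty(a)\,O(ya,f')=0\]
for every regular $y$. The function $\fL$ is balanced, because $\eta_\infty\neq1$ when $P$ is elliptic.

\begin{lemma}\label{density}
Let $f'$ be a Schwartz function on $Y(F_\infty)$ such that $\tr_\theta\tau(f')=0$ for every $\theta$-stable irreducible tempered $\tau$. Then $f'$ is balanced, and $\SO_P(f')=0$ for all regular $P$.
\end{lemma}

\begin{proof}
We argue as in \cite{she79}. Regular invariants are the same as regular stable conjugacy classes in the quasi-split unitary group over $F_\infty$. Let $m$ be the push-forward of $f'(y)dy$ to these classes. By the Weyl integration formula, $m$ is $\SO_P(f')$ times a smooth positive measure. By \cite{clo82}, each tempered stable character $\Theta$, composed with $\nu$, is up to sign the twisted character of a tempered $\tau$. Hence $\int\Theta\,dm=0$, the integral being absolutely convergent.

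At one real place, the regular classes come from the tori $T_j=(\C^\times)^j\times U(1)^{n-2j}$. Consider the stable characters induced from the stable discrete series of the Levi subgroup containing $T_j$ as an elliptic torus. They vanish on $T_{j'}$ unless $j'\geq j$. On $T_j$ they equal a fixed nowhere vanishing function, times a symmetrized unitary character of $(\C^\times)^j$, times an irreducible character of the compact group $U(n-2j)$, up to sign. All such products occur. So if $m$ vanishes on $T_{j'}$ for all $j'>j$, then it vanishes on $T_j$, by uniqueness of Fourier transforms. The same holds with one index $j$ for each real place. Descending induction gives $m=0$, and so $\SO_P(f')=0$.

Now let $\mu(z)=\prod_vz_v/(z_v\bar z_v)^{1/2}$. The unitary character $\mu\circ\det$ is $\theta$-invariant, so $f'\cdot(\mu\circ\det)$ also satisfies the hypothesis. As $\mu(\det(ya))=\mu(\det y)\eta_\infty(a)$, the vanishing of its integrals $\SO_P$ says that $f'$ is balanced.
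\end{proof}

\section{A relative trace formula}\label{sec-rtf}

For test functions $f$ on $S(\A)$ and $f'$ on $Y(\A)$, put
\[\Theta_f(g)=\sum_{s\in S(F)}f(s\cdot g),\qquad I(f)=P_H(\Theta_f),\]
and
\[I'(f')=\int_{H'(F)\backslash H'(\A)}\sum_{y\in Y(F)}f'(y\cdot h)\,dh.\]
By (H2), $D$ is a division algebra, so the automorphic quotients of $G$ and $H$ are compact.

\begin{proposition}\label{comparison}
Let $f=f_\infty\otimes\bigotimes_vf_v\in C_c^\infty(S(\A))$ and $f'=f'_\infty\otimes\bigotimes_vf'_v$, where $f'_\infty$ is a balanced Schwartz function. Suppose that $f$ and $f'$ match at infinity and at every finite place, and that both have elliptic support at the places in $\Sigma$. Then $I'(f')$ converges absolutely, and
\[I(f)=2I'(f').\]
\end{proposition}

\begin{proof}
The places in $\Sigma$ split completely in $M$. So on both sides, only invariants $P$ that are irreducible over $M$ contribute. For these, $k_P\otimes K$ is a field.

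We first prove convergence. By reduction theory we may take $h=zh_0$, with $h_0$ in a compact set and $z=\mathrm{diag}(z_1,\dots,z_n)$, where $z_i\in\R_{>0}$ and $z_i\gg z_{i+1}$. If $y$ contributes, the entries of $x=Jy$ and of $x^{-1}$ lie in a fixed fractional ideal of $M$. We have
\[P(t)=\det(tx^\sigma-x)/\det x^\sigma,\qquad J(y\cdot z)=(z_jz_kx_{jk})_{j,k}.\]
Let $1\leq i<n$. Some $x_{jk}$ with $j\leq i$ and $k\leq n-i$ is non-zero, since otherwise $P$ would have a factor of degree $i$. Let $\|\cdot\|$ be the largest archimedean absolute value of an entry of a matrix or of its inverse. Then $z_iz_{n-i}\ll\|y\cdot z\|$, and the product over $i$ gives
\[(\det z)^2z_n^{-2}\ll\|y\cdot z\|^{n-1}.\]
The norm of $\det x$ to $\Q$ is bounded above and below in absolute value, so $(\det z)^{\pm2}\ll\|y\cdot z\|^n$. Hence $z_n^{-1}$, and then $\|z\|$ and $\|y\|$, are bounded by a fixed power of $\|y\cdot z\|$. As $f'_\infty$ is a Schwartz function, $I'(f')$ converges absolutely.

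Fix $P$, and let $V_P$ be the volume of $T_P(F)\backslash T_P(\A)$. Class field theory gives an exact sequence
\[1\longrightarrow\Gamma_P\longrightarrow\bigoplus_v\Gamma_{P,v}\stackrel{\eta}{\longrightarrow}\{\pm1\}\longrightarrow1,\qquad\eta=\eta_{K/F}\circ N_{k_P/F},\]
where $\eta_{K/F}$ is the quadratic character attached to $K/F$. By Lang's theorem, at almost every place the integral points with invariant $P$ form a single orbit. Choose $y\in Y(F)_P$. By Lemma \ref{orbits}, the contribution of $P$ to $I'(f')$ is
\[V_P\sum_{a\in\Gamma_P}O(ya,f')=\frac{V_P}2\sum_{a\in\bigoplus\Gamma_{P,v}}(1+\eta(a))\,O(ya,f')=\frac{V_P}2\,\SO_P(f').\]
Here $\SO_P(f')$ is the product of the local factors, and the last equality holds because $f'_\infty$ is balanced.

It remains to show that the contribution of $P$ to $I(f)$ is $V_P\SO_P(f)$. For this it is enough that
\[S(F)_P/H(F)\longrightarrow S(\A)_P/H(\A)\]
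be bijective. Suppose that $S(\A)_P$ is non-empty. The field $k_P\otimes K$ then embeds in $B$ at every place, hence globally. So there is $(h,s)\in\widehat S_B(F)_P$. By Lemma \ref{orbits}, the adelic orbits correspond to those $a\in\bigoplus\Gamma_{P,v}$ for which $ha(s)$ is of the form $g^*g$ at every place. The rational orbits correspond to those $a\in\Gamma_P$ for which it is so globally. For an adelic orbit, taking reduced norms gives $\eta_{K/F}(\Nrd h)\eta(a)=1$. As $\Nrd h\in F^\times$, we get $a\in\Gamma_P$. The Hasse principle for Hermitian forms over $(B,*)$ now shows that $ha(s)$ is globally of the form $g^*g$.
\end{proof}

\section{Non-vanishing of Galois periods}\label{sec-period}

Let $A_+=\R_{>0}$, embedded in the center of $H'(F_\infty)$. We first recall how a cuspidal representation can be isolated.

\begin{lemma}\label{isolation}
Let $\Pi$ be a tempered cuspidal representation of $G'(\A)$ that is trivial on $A_+$. Let $\phi=\phi_\infty\otimes\phi_f\in C_c^\infty(G'(\A))$ be factorizable, and equal to the unit of the spherical Hecke algebra outside a finite set $R$. There are finitely many pairs $(\mu_i,t_i)$ with the following properties.
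\begin{enumerate}
\item $t_i$ is a product of spherical Hecke operators at places in $\cP\setminus R$.
\item $\mu_i$ is an operator on the Schwartz space of $G'(F_\infty)$, and for every irreducible unitary $\pi$ we have $\pi(\mu_i\phi_\infty)=\mu_i(\pi)\pi(\phi_\infty)$ for a scalar $\mu_i(\pi)$.
\item On $L^2(A_+G'(F)\backslash G'(\A))$, the function $\phi^\sharp=\sum_i\mu_i\phi_\infty\otimes(t_i*\phi_f)$ acts by $\Pi(\phi)$ on $\Pi$, and by zero on its orthogonal complement.
\end{enumerate}
\end{lemma}

\begin{proof}
On the subspace where the center $Z$ acts by the central character of $\Pi$, this is \cite[Theorem 3.6]{blzz21}. The hypothesis there is that $\Pi$ does not agree, at almost all places above $\cP$, with a representation induced from a cuspidal representation of a proper Levi subgroup. The conclusion isolates the cusp forms that agree with $\Pi$ at almost all such places. By Lemma \ref{rigid} and multiplicity one, the hypothesis holds and these cusp forms lie in $\Pi$.

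To remove the other central characters, let $Z_0\subset Z(\A_f)$ be a compact open subgroup that fixes $\phi_f$ and is maximal outside $R$. By Chebotarev's theorem, $Z(F_\infty)\times\prod'_{v\in\cP\setminus R}Z(F_v)$ maps onto the compact group $A_+Z(F)\backslash Z(\A)/Z_0$. So some test function on it acts on the $Z_0$-fixed vectors as the projection onto the required central character. Convolution with this function preserves the form described in (1) and (2).
\end{proof}

\begin{theorem}\label{period}
Let $\Pi$ be a conjugate self-dual, distinguished cuspidal representation of $GL_n(\A_M)$. Suppose that $\Pi$ is $\tau_0$ at every infinite place, that it is square integrable above $\Sigma$, and that $\tr_\theta\Pi_w(e_v)\neq0$ for all $w$ above $v\in\cU$. Then there is an automorphic representation $\pi$ of $G(\A)$ such that:
\begin{enumerate}
\item $\pi$ has the Satake parameters of $\Pi$ at almost all places in $\cP$;
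\item $\pi_\infty=\delta^\vee\otimes\delta$, where $\delta$ is a representation of $H(F_\infty)$ with $\ep(\delta)\neq0$;
\item $P_H$ is non-zero on the $L^0$-fixed vectors of $\pi$.
\end{enumerate}
\end{theorem}

\begin{proof}
\textit{Step 1: the choice of a test function.} By Theorem \ref{known}, we have $\Pi^\sigma\simeq\Pi^\vee\simeq\Pi^c$, and the period $P_U$ is non-zero on $\Pi$. So is the period $P_{H'}$ over $A_+H'(F)\backslash H'(\A)$. Hence the distribution
\[I_\Pi(\phi)=\sum_\varphi P_U(\Pi(\phi)\varphi)\,\overline{P_{H'}(\varphi)},\]
where $\varphi$ runs over an orthonormal basis of $\Pi$, is non-zero on some factorizable $\phi$.

If $v$ splits in $E$, then $\Pi_v=\tau\otimes\tau^\vee$ with $\tau$ stable under $\theta$. Regard its vectors as operators $Q$ on $\tau$. By Schur's lemma, the linear forms invariant under $H'(F_v)$ and $U(F_v)$ are the multiples of $\tr Q$ and of $\tr(A_\tau Q)$ respectively. By \eqref{twisted}, $I_\Pi(\phi)$ is therefore proportional to $\tr_\theta\tau(\phi_v^Y)$ as a function of $\phi_v$. Also, every test function on $Y(F_v)$ is of the form $\phi_v^Y$. Changing finitely many components of $\phi$, we may thus assume that $I_\Pi(\phi)\neq0$ and that
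\begin{itemize}
\item $\phi_\infty^Y=\fL$;
\item $\phi_v^Y=e_v$ for $v\in\cU$;
\item $\phi_v^Y$ has elliptic support for $v\in\Sigma$.
\end{itemize}
For the last condition, note that $\tr_\theta\tau(f')$ is, up to sign, the trace of the function \eqref{push} on a square integrable representation of $GL_n(F_v)$. The character of such a representation is not zero on the regular elliptic set.

\textit{Step 2: the spectral side for $G'$.} By Theorem \ref{galois}, $\Pi$ is tempered. Apply Lemma \ref{isolation}, with $R\supset\Sigma$, and put $f'=(\phi^\sharp)^Y$. By the Hasse principle, the rational points of $1\cdot G'(\A)$ form the orbit $1\cdot G'(F)$. So integrating the kernel of $\phi^\sharp$ over $U(F)\backslash U(\A)$ in the first variable gives
\begin{equation}\label{kernel}
\int_{A_+}\sum_{y\in Y(F)}f'(y\cdot ag)\,da=\sum_\varphi P_U(\Pi(\phi)\varphi)\,\overline{\varphi(g)}.
\end{equation}
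Let $\T$ be the spherical Hecke algebra of $G$ at those places of $\cP\setminus R$ that are not involved in any $t_i$. It acts by right translation on functions on $S(\A)$. It also acts on functions on $Y(\A)$ and $G'(\A)$, as in Lemma \ref{matching} (4). Let $\lambda$ be its character on $\overline\Pi$. Applying $t\in\T$ to \eqref{kernel} and integrating over $A_+H'(F)\backslash H'(\A)$, we get
\begin{equation}\label{spectral}
I'(t\cdot f')=\lambda(t)I_\Pi(\phi).
\end{equation}

\textit{Step 3: the transfer.} By \eqref{twisted}, for every tempered $\theta$-stable $\tau$ we have
\[\tr_\theta\tau\big((\mu_i\phi_\infty)^Y\big)=\mu_i(\tau\otimes\tau^\vee)\tr_\theta\tau(\fL)=\mu_i(\Pi_\infty)\tr_\theta\tau(\fL).\]
The second equality holds because $\tr_\theta\tau(\fL)=0$ unless $\tau\otimes\tau^\vee=\Pi_\infty$. So Lemma \ref{density} applies to $(\mu_i\phi_\infty)^Y-\mu_i(\Pi_\infty)\fL$. It shows that $(\mu_i\phi_\infty)^Y$ is balanced and matches a multiple of $\fE$.

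The operators $t_i$ do not affect the places in $\cU\cup\Sigma$, and by (H1) every other finite place splits in $K$ or in $K'$. So Lemma \ref{matching} provides a match for each term of $f'$ at every finite place, equal to $1_{S(\oo_v)}$ almost everywhere. Summing over $i$, we obtain a function
\[f=\fE\otimes f_f\in C_c^\infty(S(\A))\]
whose component at each $v\in\cU$ is $1_{L_v}$. In particular $f$ is $L^0$-invariant. By Proposition \ref{comparison}, the equivariance in Lemma \ref{matching} (4), and \eqref{spectral},
\[I(t\cdot f)=2\lambda(t)I_\Pi(\phi)\qquad(t\in\T).\]

\textit{Step 4: the spectral side for $G$.} Decompose $L^2(G(F)\backslash G(\A))$ into irreducible subspaces $\pi$. The expansion $\Theta_f=\sum_\pi\Theta_f^\pi$ of the smooth function $\Theta_f$ converges absolutely and uniformly. Thus
\[\sum_\pi\lambda_\pi(t)P_H(\Theta_f^\pi)=2\lambda(t)I_\Pi(\phi),\]
where $\lambda_\pi$ is the character of $\T$ on $\pi$. By the Stone-Weierstrass theorem on the compact space of unitary Satake parameters, there is a $\pi$ with $\lambda_\pi=\lambda$ and $P_H(\Theta_f^\pi)\neq0$.

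The vector $\Theta_f^\pi$ is fixed by $L^0$. Since $P_H$ is invariant under the diagonal subgroup of $G(F_\infty)=H(F_\infty)^2$, we have $\pi_\infty=\delta^\vee\otimes\delta$. As in Step 1, Schur's lemma shows that $f_\infty\mapsto P_H(\Theta^\pi_{f_\infty\otimes f_f})$ is a multiple of $\tr\delta(f_\infty)$. Hence $\ep(\delta)\neq0$. The complex conjugate of $\pi$ has the three required properties.
\end{proof}

\section{The cohomology of Kottwitz varieties}\label{sec-coh}

The results of this section are essentially due to Kottwitz \cite{kot92} and Clozel \cite{clo91,clo93}. We give the deductions because we need the exact multiplicities. The signatures are still arbitrary, and we put
\[N=\prod_{v|\infty}\binom n{p_v}^2.\]
This is the Euler characteristic of the compact dual of $\cD\times\cD$.

\subsection{The Galois action}\label{action}

Let $L=\widetilde L\cap G(\A_f)$, and let $g_j$ represent the finitely many double cosets $\widetilde G(\Q)_+G(\A_f)\backslash\widetilde G(\A_{\Q,f})/\widetilde L$. A positive rational number that is a unit at every prime is $1$. Therefore
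\begin{equation}\label{pieces}
X(\C)=\coprod_j\Sh_{L_j},\qquad L_j=g_jLg_j^{-1}.
\end{equation}
We may take $g_j$ trivial at almost all primes. At $v\in\cU$, the two components of $g_j$ have the same similitude factor, so they can be made equal by multiplying $g_j$ on the left by an element of $G(\A_f)$. With this choice, $L_j$ is good if $L$ is good. Every neat $L$ arises from some neat $\widetilde L$.

Write
\[H^i(X_{\overline\Q},\overline\Q_\ell)=\bigoplus_{\widetilde\pi}\widetilde\pi^{\widetilde L}\otimes V^i(\widetilde\pi),\]
where $\widetilde\pi$ runs over irreducible representations of $\widetilde G(\A_{\Q,f})$. Let $k_0\subset\C$ be the Galois closure of $M$ over $\Q$. By \cite[Theorem 1]{kot92}, for each $\widetilde\pi$ that occurs there is an integer $a$ such that, for almost all primes $p$ split in $k_0$, all $\mathfrak p|p$ and all $m\geq1$,
\begin{equation}\label{kottwitz}
\sum_i(-1)^i\tr\big(\mathrm{Frob}_{\mathfrak p}^m\mid V^i(\widetilde\pi)\big)=a\,p^{md}\tr(r_{\mathfrak p}^m).
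\end{equation}
Here $r_{\mathfrak p}$ is the image of the Satake parameter of $\widetilde\pi_p$ in the $N$-dimensional representation attached to the Shimura datum.

The Hodge cocharacter is the product of a cocharacter of $G$ and a central cocharacter, and the central character of $\widetilde\pi$ has finite order. So $r_{\mathfrak p}$ is a tensor product of exterior powers of Satake parameters for $G$, or of their duals, multiplied by $\psi(\mathfrak p)$ for a Hecke character $\psi$ of $k_0$ of finite order. For the signature of Theorem \ref{1}, this reads
\begin{equation}\label{tensor}
r_{\mathfrak p}=\psi(\mathfrak p)\,(t_w\otimes t_{\sigma w})^{\pm1}.
\end{equation}
Here $M$ is embedded in $k_0$ by an extension of the indefinite place of $F$, $w$ is the place of $M$ below $\mathfrak p$, and $t_w$ is the Satake parameter at $w$. The sign depends only on conventions and plays no role.

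By Deligne's purity theorem, there is no cancellation between different degrees in \eqref{kottwitz}. Thus:
\begin{enumerate}
\item[(W)] The degrees $i$ with $V^i(\widetilde\pi)\neq0$ are the numbers $2d+2\log_p|\alpha|$, for $\alpha$ an eigenvalue of $r_{\mathfrak p}$. They depend only on the Satake parameters for $G$, and they all have the same parity, since $(-1)^i$ is the sign of $a$.
\end{enumerate}

\subsection{Base change and multiplicities}

\begin{lemma}\label{spherical}
Let $\Pi$ be as in Theorem \ref{galois}, and let $w$ lie above $v\in\cU$. Then $\tr_\theta\Pi_w(e_v)\in\{0,\pm1\}$. If this trace is non-zero, then $\Pi_w$ is unramified and has trivial central character.
\end{lemma}

\begin{proof}
If $v$ is unramified in $K$, then $e_v$ is the unit of the spherical Hecke algebra, and the assertions on the trace and the ramification are clear. The central character of $\Pi$ is conjugate self-dual and trivial at infinity, so it is trivial on $\A_E^\times$. If it is unramified at $w$, it is therefore trivial there.

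Let $v$ be ramified in $K$. By \cite[Theorems 2.4.2, 2.4.10 and 3.2.1]{mok15}, $\Pi_w$ is the standard base change of a tempered $L$-packet of $H(F_v)$ (the sign of $\Pi$ is read off at infinity), and
\[\tr_\theta\Pi_w(e_v)=\pm\sum_\delta\dim\delta^{L_v},\]
where $\delta$ runs over the packet. The Iwahori-Hecke algebra of a ramified quasi-split unitary group has equal parameters. So a tempered $\delta$ with $\delta^{L_v}\neq0$ is a constituent of a unitary unramified principal series \cite{mac71}. If there is such a $\delta$, the packet consists of the constituents of this principal series, and the sum is $1$ by the Iwasawa decomposition. In that case $\Pi_w$ is induced from unramified characters $\chi_i^{\pm1}$, together with the trivial character if $n$ is odd.
\end{proof}

For an irreducible representation $\varrho$ of $\cG$, put $W^i(\varrho)=\Hom_\cG(\varrho,\cH^i)$. Recall from \cite{bad08} that automorphic representations of $D^\times$ have multiplicity one, and that the Jacquet-Langlands correspondence sends them injectively into the discrete spectrum of $GL_n(\A_M)$.

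\begin{proposition}\label{cohomology}
Suppose that $W^*(\varrho)\neq0$. Then there is a $\theta$-stable automorphic representation $\Pi^D$ of $D^\times$ that agrees with $\varrho$ on each factor $D_w^\times$ of $\cG$. We call its Jacquet-Langlands transfer $\Pi$ a \emph{base change} of $\varrho$. If $\Pi$ is cuspidal, then:
\begin{enumerate}
\item $\Pi$ is unique, satisfies the hypotheses of Theorem \ref{galois}, and is square integrable above $\Sigma$;
\item $\tr_\theta\Pi_w(e_v)\neq0$ for all $w$ above $v\in\cU$;
\item $W^i(\varrho)=0$ for $i\neq2d$, and $\dim W^{2d}(\varrho)=N$.
\end{enumerate}
\end{proposition}

\begin{proof}
By \eqref{pieces} and (W), the degrees in which $\varrho$ occurs have the same parity. So
\[e(\varrho)=\sum_i(-1)^i\dim W^i(\varrho)\neq0.\]
We use the base change identity for the unitary group of the division algebra $D$ (\cite[\S4]{clo91}, \cite[\S A.3]{cl99}). It says that there is a constant $\kappa$ such that
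\[\sum_\pi m(\pi)\ep(\pi_\infty)\tr\pi_f(f)=\kappa\sum_{\Pi^D}\tr\big(\theta\circ\Pi^D(\fL\otimes f')\big)\]
whenever $f$ and $f'$ match, in the sense of stable base change, at every finite place of $E$. Here $\pi$ runs over the automorphic representations of $G(\A)$, with multiplicities $m(\pi)$, and $\Pi^D$ runs over the $\theta$-stable automorphic representations of $D^\times$.

Take the functions $1_{L_v}$ and $e_v$ at the places above $\cU$. The other finite places of $E$ split in $M$. There every $f$ has a match, and twisted traces are ordinary traces up to sign. Matsushima's formula and the linear independence of characters of $\cG$ give
\begin{equation}\label{count}
e(\varrho)=\kappa\sum_{\Pi^D}\pm\tr_\theta\Pi^D_\infty(\fL)\prod_{v\in\cU}\prod_{w|v}\tr_\theta\Pi^D_w(e_v),
\end{equation}
where the sum is now over those $\Pi^D$ that agree with $\varrho$. In particular there is such a $\Pi^D$ with a non-zero term, and we take $\Pi$ to be its transfer.

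To find $\kappa$, let $\varrho$ be trivial. By strong approximation and Chebotarev's theorem, only the trivial representations of $G(\A)$ and of $D^\times$ then occur. The left hand side of \eqref{count} is $N$. On the right hand side the sign is $+$, each real place of $E$ contributes $2^n$, and $\int e_v=\mathrm{vol}(L_v)=1$ by the Weyl integration formula. Thus $\kappa=2^{-n[E:\Q]}N$.

Now suppose that $\Pi$ is cuspidal, so that its local components are generic. Those above $\Sigma$ come from a division algebra, and hence are square integrable. As its term in \eqref{count} is non-zero, $\Pi$ is $\tau_0$ at infinity and satisfies (2). It is conjugate self-dual because $\Pi^D$ is $\theta$-stable. So it is tempered by Theorem \ref{galois}, and by Lemma \ref{rigid} the sum in \eqref{count} has only one term. Lemma \ref{spherical} now gives $|e(\varrho)|=N$. Finally, temperedness and (W) show that $\varrho$ occurs only in degree $2d$.
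\end{proof}

\section{Galois cycles and Tate classes}\label{sec-tate}

\subsection{The classes of Galois cycles}

Translates of Galois cycles are Galois cycles, and their direct and inverse images under a change of level are sums of Galois cycles. So $\cZ$ is a $\cG$-submodule of $\cH^{2d}$, and $\cZ^{L'}$ is spanned by the Galois cycles on $\Sh_{L^0L'}$. The space $\cZ$ is stable under complex conjugation. As Galois cycles are connected, it is also stable under multiplication by locally constant functions.

\begin{proof}[Proof of Theorem \ref{2}]
By Theorem \ref{known} and Proposition \ref{cohomology}, $\Pi$ satisfies the hypotheses of Theorem \ref{period}. Let $\pi$ be the representation given there. It is cohomological and has $L^0$-fixed vectors, so its $\cG$-component occurs in $\cH^*$. By Lemma \ref{rigid}, the base change of this component is $\Pi$. So this component is $\varrho$.

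On $\pi=(\delta^\vee\otimes\delta)\otimes\pi_f$, the period is the product of the natural pairing and a linear form $\ell_f$ on $\pi_f$. Choose $u\in\pi_f^{L^0}$ with $\ell_f(u)\neq0$, and a neat good $L$ fixing $u$. Let $\mathfrak k\oplus\mathfrak p$ be the Cartan decomposition for $H(F_\infty)$, so that $\dim\mathfrak p=2d$. As $\ep(\delta)\neq0$, the cohomology of $\delta$ is non-zero in some degree $i$. By Poincar\'e duality \cite[Chapter I]{bw00}, there are cocycles
\[\omega_1\in\Hom_{\mathfrak k}(\wedge^{2d-i}\mathfrak p,\delta^\vee),\qquad\omega_2\in\Hom_{\mathfrak k}(\wedge^i\mathfrak p,\delta)\]
whose product $\langle\omega_1\wedge\omega_2\rangle\in\Hom(\wedge^{2d}\mathfrak p,\C)\simeq\C$ is non-zero. The tensor $\omega=\omega_1\otimes\omega_2\otimes u$ is a closed $2d$-form on $\Sh_L$, and its class lies in the $\varrho$-isotypic part. Up to a non-zero constant,
\begin{equation}\label{integral}
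\int_{H(F)\backslash\Delta\times H(\A_f)/L\cap H(\A_f)}\omega=\langle\omega_1\wedge\omega_2\rangle\,\ell_f(u)\neq0.
\end{equation}
The domain of integration maps to a sum of Galois cycles. So $\cZ$ pairs non-trivially with the $\varrho$-isotypic part, and it contains $\varrho^\vee=\overline\varrho$. By complex conjugation, it contains $\varrho$.
\end{proof}

\begin{corollary}\label{essential}
In \eqref{integral}, one may take $u$ to be a pure tensor whose component is the essential vector at every finite place $v\notin\Sigma$ that splits in $K$.
\end{corollary}

\begin{proof}
Start with a pure tensor $u$ with $\ell_f(u)\neq0$; it is spherical almost everywhere. At a place $v$ as in the statement, $\pi_v$ is a generic representation of $GL_n(E_v)$. Its $GL_n(F_v)$-invariant linear form is unique up to a scalar \cite{fli91}, so it is a factor of $\ell_f$. If $E_v$ is a field, this form is non-zero on the essential vector by \cite[Theorem 1.1]{am17}. If $v$ splits in $E$, the form is the natural pairing. It is non-zero on the two essential vectors, since they span the fixed spaces of the same compact open subgroup in a representation and in its contragredient.
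\end{proof}

A Tate class will give distinction only with respect to a character. The next lemma deals with this.

\begin{lemma}\label{twist}
Let $\varrho$ occur in $\cH^*$, with cuspidal base change $\Pi$. Suppose that $\Pi$ is not isomorphic to its twist by any non-trivial character of finite order, and that $\Pi^\sigma\simeq\Pi^\vee\otimes\chi$ for a Hecke character $\chi$ of finite order. Then $\varrho$ occurs in $\cZ$.
\end{lemma}

\begin{proof}
Applying $\sigma$ to the given isomorphism shows that $\chi^\sigma=\chi$. So $\chi$ factors through $N_{M/K}$. By Theorem \ref{known} and the absence of self-twists, there is a unique character $\chi_0$ of finite order for which $\Pi$ is $\chi_0$-distinguished, and the same uniqueness holds for $\Pi^c$. But $\Pi^c\simeq\Pi^\vee$ is both $\chi_0^c$-distinguished and $\chi_0^{-1}$-distinguished. Hence $\chi_0\chi_0^c=1$, and the restriction of $\chi_0$ to $\A^\times$ is $1$ or $\eta_{K/F}$. As $\chi_0$ is trivial at infinity, the restriction is $1$. Thus
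\[\chi_0(x)=\xi_0(x/x^c)\]
for a character $\xi_0$ of $U_1(F)\backslash U_1(\A)$ that is trivial at infinity, where $U_1$ is the norm one torus of $K/F$.

We claim that $\xi_0$ is trivial on $\det L_v$ for $v\in\cU$. By Proposition \ref{cohomology} and Lemma \ref{spherical}, both components of $\Pi$ above $v$ are unramified with trivial central character. So $\chi_{0,v}$ is unramified and $\chi_{0,v}^n=1$. It is also trivial on $F_v^\times$. Hence $\chi_{0,v}=1$, unless $v$ is ramified in $K$ and $n$ is even. In that case $L_v$ is generated by unipotent elements and by the maximal compact subgroup of a torus $(K_v^\times)^{n/2}$. On this torus $\xi_0\circ\det$ is $\chi_{0,v}$ in each coordinate, and the claim follows.

Let $C\subset U_1(\A_E)$ be the compact subgroup $U_1(E\otimes\R)\det(L^0)$. Suppose that $x\in U_1(\A)$ is of the form $\gamma z$, with $\gamma\in U_1(E)$ and $z\in C$. Looking at a place in $\cP$, where $z$ is trivial, we see that $\gamma\in U_1(F)$. So $z\in C\cap U_1(\A)$, and $\xi_0(x)=1$ by the claim. Hence $\xi_0$ extends to a character $\xi$ of the compact group $U_1(E)\backslash U_1(\A_E)/C$.

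Multiplication by the locally constant function $\xi\circ\Nrd$ is an automorphism of $\cH^*$ that preserves $\cZ$. It carries the $\varrho\otimes\xi^{-1}$-isotypic part onto the $\varrho$-isotypic part. The base change of $\varrho\otimes\xi^{-1}$ is $\Pi\otimes\xi_M^{-1}$, where $\xi_M(x)=\xi(x/x^c)$. It is distinguished, since $\xi_M$ extends $\chi_0$. By Theorem \ref{2}, $\varrho\otimes\xi^{-1}$ occurs in $\cZ$, and so does $\varrho$.
\end{proof}

\subsection{Proof of Theorem \ref{1}}

We now have $d=n-1$ and $N=n^2$. By a Tate class we mean a vector of $H^{2i}(X_{\overline\Q},\overline\Q_\ell(i))$ with open stabilizer. Classes of algebraic cycles on $X_\C$ are classes of cycles on $X_{\overline\Q}$, so they are Tate classes. It is enough to show that the classes listed in the theorem span all Tate classes. The surjectivity of \eqref{tate} then follows by descending the coefficients to $\Q_\ell$ and averaging cycles over their Galois conjugates.

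Let $\T$ be the spherical Hecke algebra of $G$ at the places of $\cP$ outside a large finite set. At these places $G(F_v)$ is a direct factor of $\widetilde G(\A_{\Q,f})$, so $\T$ acts by a character on each $\widetilde\pi^{\widetilde L}$. It commutes with the Galois action and respects \eqref{pieces}. We treat each eigenspace $H^*(X)[\lambda]$ separately.

Choose $j$, and a representation $\varrho$ with eigenvalues $\lambda$ that contributes to $H^*(\Sh_{L_j})$. Let $\Pi$ be its base change. The reduced norm one subgroup of $D_{w_0}^\times$ is normal and lies in $L_j$, so $\varrho_{w_0}$ is a character. By \cite{bad08}, $\Pi_{w_0}$ is either a character or a twist of the Steinberg representation.

Suppose first that $\Pi_{w_0}$ is a character. By strong approximation, $\Pi$ is one dimensional. Then every automorphic representation of $G(\A)$ with eigenvalues $\lambda$ is one dimensional at some place in $\cP\setminus\Sigma$, and hence is one dimensional. So on each connected component of $X(\C)$, the classes in $H^*(X)[\lambda]$ are represented by invariant forms on $\cD\times\cD$. The compact dual is $\mathbb P^d\times\mathbb P^d$, so these forms are polynomials in the two K\"ahler forms. The latter are proportional to the first Chern forms of the two summands of the tangent bundle. This settles the first case.

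Suppose now that $\Pi_{w_0}$ is a twist of the Steinberg representation. A discrete representation with a generic component is cuspidal, so $\Pi$ is cuspidal. By Lemma \ref{rigid}, $\varrho$ is the only representation with eigenvalues $\lambda$ that can contribute to any of the $\Sh_{L_j}$. By Proposition \ref{cohomology}, $H^*(X)[\lambda]$ is concentrated in degree $2d$, and
\begin{equation}\label{dimension}
\dim H^{2d}(X)[\lambda]=n^2\sum_j\dim\varrho^{L'_j}.
\end{equation}
Here the sum is over those $j$ for which $\varrho$ occurs in the space $\cH^*$ attached to $L_j^0$.

Let $\rho$ be the Galois representation attached to $\Pi$, and put
\[V=\rho\otimes\rho^\sigma(d)=\Hom(\rho^\vee(-d),\rho^\sigma).\]
Let $\widetilde\pi$ have eigenvalues $\lambda$. By \eqref{kottwitz}, \eqref{tensor} and Chebotarev's theorem, the semisimplification of $V^{2d}(\widetilde\pi)(d)$, restricted to a small enough open subgroup, is a sum of copies of $V$ or of $V^\vee$. By Theorem \ref{galois}, $\rho$ and $\rho^\sigma$ are irreducible on every open subgroup. So the space $V_0$ of vectors of $V$ with open stabilizer has dimension at most one. The corresponding space for $V^\vee$ has the same dimension, as $V$ is semisimple. Since $\dim V=n^2$, we deduce from \eqref{dimension} that
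\begin{equation}\label{upper}
\dim\{\text{Tate classes in }H^{2d}(X)[\lambda](d)\}\leq\dim V_0\cdot\sum_j\dim\varrho^{L'_j}.
\end{equation}

If $V_0=0$, there is nothing to prove. Otherwise $\Gal(\overline\Q/M)$ acts on $V_0$ by a character $\chi$ of finite order, and $\rho^\sigma\simeq\rho^\vee(-d)\otimes\chi$. By strong multiplicity one, $\Pi^\sigma\simeq\Pi^\vee\otimes\chi$. Moreover $\Pi$ has no non-trivial self-twist of finite order, since $\rho$ would be reducible on its kernel. So Lemma \ref{twist} applies for each $j$ in the sum. It shows that the span of the Galois cycles on $\Sh_{L_j}$ meets $H^{2d}(\Sh_{L_j})[\lambda]$ in a space of dimension at least $\dim\varrho^{L'_j}$. These spaces consist of Tate classes, and together they attain the bound \eqref{upper}. Hence they span all Tate classes in $H^{2d}(X)[\lambda](d)$. This completes the proof of Theorem \ref{1}. \qed

\begin{thebibliography}{BLZZ21}

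\bibitem[AM17]{am17} U. K. Anandavardhanan and N. Matringe, \textit{Test vectors for local periods}, Forum Math. 29 (2017).

\bibitem[Bad08]{bad08} A. I. Badulescu, \textit{Global Jacquet-Langlands correspondence, multiplicity one and classification of automorphic representations}, Invent. Math. 172 (2008).

\bibitem[BLZZ21]{blzz21} R. Beuzart-Plessis, Y. Liu, W. Zhang and X. Zhu, \textit{Isolation of cuspidal spectrum, with application to the Gan-Gross-Prasad conjecture}, Ann. of Math. 194 (2021).

\bibitem[BMM16]{bmm16} N. Bergeron, J. Millson and C. M{\oe}glin, \textit{The Hodge conjecture and arithmetic quotients of complex balls}, Acta Math. 216 (2016).

\bibitem[BR92]{br92} D. Blasius and J. Rogawski, \textit{Tate classes and arithmetic quotients of the two-ball}, in: The zeta functions of Picard modular surfaces, CRM, Montr\'eal, 1992.

\bibitem[BW00]{bw00} A. Borel and N. Wallach, \textit{Continuous cohomology, discrete subgroups, and representations of reductive groups}, 2nd ed., Amer. Math. Soc., 2000.

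\bibitem[Car14]{car14} A. Caraiani, \textit{Monodromy and local-global compatibility for $l=p$}, Algebra Number Theory 8 (2014).

\bibitem[CL99]{cl99} L. Clozel and J.-P. Labesse, \textit{Changement de base pour les repr\'esentations cohomologiques de certains groupes unitaires}, Ast\'erisque 257 (1999), 119--133.

\bibitem[Clo82]{clo82} L. Clozel, \textit{Changement de base pour les repr\'esentations temp\'er\'ees des groupes r\'eductifs r\'eels}, Ann. Sci. \'Ecole Norm. Sup. 15 (1982).

\bibitem[Clo91]{clo91} L. Clozel, \textit{Repr\'esentations galoisiennes associ\'ees aux repr\'esentations automorphes autoduales de $GL(n)$}, Publ. Math. IH\'ES 73 (1991).

\bibitem[Clo93]{clo93} L. Clozel, \textit{On the cohomology of Kottwitz's arithmetic varieties}, Duke Math. J. 72 (1993).

\bibitem[Fli88]{fli88} Y. Flicker, \textit{Twisted tensors and Euler products}, Bull. Soc. Math. France 116 (1988).

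\bibitem[Fli91]{fli91} Y. Flicker, \textit{On distinguished representations}, J. Reine Angew. Math. 418 (1991).

\bibitem[GW14]{gw14} J. Getz and E. Wambach, \textit{Twisted relative trace formulae with a view towards unitary groups}, Amer. J. Math. 136 (2014).

\bibitem[HLR86]{hlr86} G. Harder, R. P. Langlands and M. Rapoport, \textit{Algebraische Zyklen auf Hilbert-Blumenthal-Fl\"achen}, J. Reine Angew. Math. 366 (1986).

\bibitem[HT01]{ht01} M. Harris and R. Taylor, \textit{The geometry and cohomology of some simple Shimura varieties}, Ann. of Math. Studies 151, 2001.

\bibitem[Jac10]{jac10} H. Jacquet, \textit{Distinction by the quasi-split unitary group}, Israel J. Math. 178 (2010).

\bibitem[Kli87]{kli87} C. Klingenberg, \textit{Die Tate-Vermutungen f\"ur Hilbert-Blumenthal-Fl\"achen}, Invent. Math. 89 (1987).

\bibitem[Kot86]{kot86} R. Kottwitz, \textit{Base change for unit elements of Hecke algebras}, Compositio Math. 60 (1986).

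\bibitem[Kot92]{kot92} R. Kottwitz, \textit{On the $\lambda$-adic representations associated to some simple Shimura varieties}, Invent. Math. 108 (1992).

\bibitem[Lab91]{lab91} J.-P. Labesse, \textit{Pseudo-coefficients tr\`es cuspidaux et $K$-th\'eorie}, Math. Ann. 291 (1991).

\bibitem[Lai85]{lai85} K. F. Lai, \textit{Algebraic cycles on compact Shimura surface}, Math. Z. 189 (1985).

\bibitem[LRS99]{lrs99} W. Luo, Z. Rudnick and P. Sarnak, \textit{On the generalized Ramanujan conjecture for $GL(n)$}, Proc. Sympos. Pure Math. 66, Part 2, 1999.

\bibitem[Mac71]{mac71} I. G. Macdonald, \textit{Spherical functions on a group of $p$-adic type}, Ramanujan Institute, Madras, 1971.

\bibitem[Mok15]{mok15} C. P. Mok, \textit{Endoscopic classification of representations of quasi-split unitary groups}, Mem. Amer. Math. Soc. 235 (2015).

\bibitem[MR87]{mr87} V. K. Murty and D. Ramakrishnan, \textit{Period relations and the Tate conjecture for Hilbert modular surfaces}, Invent. Math. 89 (1987).

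\bibitem[Ram04]{ram04} D. Ramakrishnan, \textit{Algebraic cycles on Hilbert modular fourfolds and poles of $L$-functions}, in: Algebraic groups and arithmetic, Tata Inst. Fund. Res., 2004.

\bibitem[She79]{she79} D. Shelstad, \textit{Characters and inner forms of a quasi-split group over $\R$}, Compositio Math. 39 (1979).

\bibitem[TY07]{ty07} R. Taylor and T. Yoshida, \textit{Compatibility of local and global Langlands correspondences}, J. Amer. Math. Soc. 20 (2007).

\end{thebibliography}

\end{document}
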